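\documentclass[leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diam}{\operatorname{Diam}}
\newcommand{\dist}{\operatorname{Dist}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\begin{document}
\title{\bf Exponential sums, zigzag skeletons, and the diameter of projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In this paper, we determine how long a plane algebraic curve can be. The intrinsic Fubini--Study diameters of smooth curves of degree $d$ in $\CP^2$ have supremum exactly $\pi d/2$, which is $d$ times the diameter of a line (theorem \ref{T1}). For hypersurfaces of any fixed dimension the supremum also grows linearly in $d$ (theorem \ref{T2}). The long hypersurfaces are zero sets of exponential sums with very few terms. A random hypersurface, on the other hand, has bounded diameter and a uniform spectral gap (theorem \ref{T4}).

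The degree of a smooth plane curve fixes its area and its topology, but not its metric. Bogomolov \cite{B} initiated the study of the diameter by showing that it has no bound independent of the degree. Feng and Schumacher \cite{FS} proved the bound $O(d^4)$. Ancona and Gayet \cite{AG} improved this to $O(d^3)$, and to $O(k^{3r})$ for zero sets of sections of $E\otimes L^k$ with $E$ of rank $r$. A linear upper bound with a non-optimal constant can also be extracted from the standard monotonicity formula for minimal submanifolds. As far as we know, no curves with linearly growing diameter were known, so the true order of growth was open.

Where should one look for long hypersurfaces? Our answer resembles a construction of Ruan \cite{R}. He observed that a sum of few peak sections is an exponential sum, and that its zero set stays near a real \textsf{skeleton}, the locus where the two largest terms have equal size. The global shape of the hypersurface can then be read off from the skeleton. This is in contrast with Donaldson's hypersurfaces \cite{D}, which fill the ambient manifold evenly. Ruan used this principle to reprove Donaldson's theorems. We prescribe a skeleton that folds back and forth $d$ times.

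Here is the construction for plane curves. For small $t>0$, consider
\[
F_t=y^d+t\,x_1y^{d-1}+t^4x_0^2y^{d-2}+t^9x_1^3y^{d-3}+t^{16}x_0^4y^{d-4}+\cdots .
\]
In logarithmic coordinates this is an exponential sum with $d+1$ terms. In the plane of $u=\log|x_1/x_0|$ and $\log|y/x_0|$, its skeleton contains a zigzag with $d$ edges, whose corners are at $u=(-1)^{j}|\log t|/j$ for $0<j<d$. The whole curve is close to the line $y=0$, whose meridians have length element $du/(2\cosh u)$ and total length $\pi/2$. As $t\to0$, each edge becomes a full copy of that line, and consecutive copies are joined alternately at its two poles.

It turns out that nothing is longer. The area of a domain in a projective curve determines the holonomy of the Hopf bundle along its boundary, and a short loop has small holonomy. This gives an isoperimetric inequality that is periodic in the area, and integrating it gives exactly $\pi d/2$. In dimension $n\geq2$ the same ideas place the supremum between $\pi d/(2n)$ and $\pi d/2$. We do not determine the constant in that case.

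In the last section we turn to evenly distributed hypersurfaces. For a random plane curve, \cite{AG} gives $\lambda_1\geq\exp(-d^{11/2})$ with high probability. It asks whether a polynomial bound holds, and how the diameter behaves. We show that $\lambda_1$ and the diameter are both of order $1$, for random hypersurfaces of projective space in every dimension. The proof also gives $\lambda_1\geq c/\log(1/\varrho)$ for every smooth plane curve that is a single graph at scale $\varrho$ (theorem \ref{T3}).

Several ideas are borrowed. Domination by one term is also the basis of Viro's patchworking and of the theory of amoebas (see \cite{Mi}), and a zigzagging tropical curve was used in \cite{ABGJ} to build central paths of large total curvature. Lemma \ref{hol} is the known isoholonomic inequality \cite{Mo,HS}. Comparing a variety with its projective translates, as we do in section 5, is familiar from connectedness theorems \cite{FH} and from the theory of laminations \cite{FoS}. The passage from (\ref{pp}) to (\ref{fk}) follows the method of \cite{CS}.

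\medskip\noindent{\bf Convention of notations:} $\CP^N$ carries the quotient metric of the unit sphere, so a line has diameter $\pi/2$ and a curve of degree $d$ has area $\pi d$. $\dist_X$ and $\diam X$ refer to paths inside $X$, and $\lambda_1(X)$ is the first positive eigenvalue of the Laplacian. $D(n,d)$ is the supremum of $\diam X$ over smooth hypersurfaces $X\subset\CP^{n+1}$ of degree $d$. The letters $c,C$ denote positive constants that depend at most on $n$ and may change from line to line.

\section{Sparse polynomial (exponential sum)}
Let $n\geq1$, $d\geq2$ and $0<t<1/4$. Write points of $\CP^{n+1}$ as $[x:y]$ with $x=(x_0,\dots,x_n)$, and let $e_0,\dots,e_n$ be the standard basis of $\mathbb{C}^{n+1}$. The subscripts of $x_j$ and $e_j$ are read modulo $n+1$. Put
\[
F=\sum_{j=0}^d t^{j^2}x_j^{\,j}\,y^{d-j}+R .
\]
Here $R$ is a homogeneous polynomial of degree $d$, and the moduli of its coefficients add up to at most $t^{d^2+1}$. Since smooth hypersurfaces are dense, we can choose $R$ so that $X_t=\{F=0\}$ is smooth. The point $[0:1]$ is not on $X_t$. We may therefore normalize $|x|=1$, which makes $|y|$ and $|x_j|$ continuous functions on $X_t$.

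The next proposition says that $X_t$ stays near its skeleton. It is similar to the estimate of \cite[proposition 2.1]{R}.

\begin{prop}\label{skel}
On $X_t$ we have $|y|<2t$. For $0<j<d$ the following hold.

(1) A point of $X_t$ with $|y|=t^{2j}$ satisfies $|x_j|\leq\delta:=(4t)^{1/d}$.

(2) $F(e_j,y)$ has $d-j$ roots with $|y|<t^{2j}$ and $j$ roots with $|y|>t^{2j}$.
\end{prop}
\pf If $|y|\geq2t$, then
\[
\frac{|F-y^d|}{|y|^d}\leq\sum_{i=1}^d\frac{t^{i^2}}{(2t)^i}+\frac{t^{d^2+1}}{(2t)^d}<\sum_{i=1}^d2^{-i}+2^{-d}=1,
\]
so $F\neq0$. Now let $|y|=t^{2j}$ and $b=t^{2jd-j^2}\geq t^{d^2}$. The $i$-th term of $F$ has modulus $b\,t^{(i-j)^2}|x_i|^i$, and $|R|\leq bt$. Hence
\[
|F-t^{j^2}x_j^{\,j}y^{d-j}|\leq b\Big(\frac{2t}{1-t}+t\Big)\leq4tb .
\]
At a zero of $F$ this forces $|x_j|^j\leq4t<1$, which gives (1). At $x=e_j$ the $j$-th term has modulus $b>4tb$, and (2) follows from Rouch\'e's theorem.
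\epf

\begin{lm}\label{walls}
A path in $\CP^n$ that meets all $n+1$ coordinate hyperplanes has length at least $\pi/2$.
\end{lm}
\pf Let $x:[0,l]\to S^{2n+1}$ be a horizontal lift parameterized by arc length. The hyperplanes have no common point, so $l>0$. Each $x_j$ vanishes somewhere. Wirtinger's inequality on the two sides of such a zero gives $\int|x_j|^2\leq(2l/\pi)^2\int|x_j'|^2$. Summing over $j$, we get $l\leq(2l/\pi)^2\,l$.
\epf

\begin{prop}\label{long}
There are points $p,q\in X_t$ with
\[
\sqrt{1+4t^2}\,\dist_{X_t}(p,q)\geq\frac\pi2\Big(\Big\lfloor\frac{d-2}n\Big\rfloor+2\Big)-2(d-1)\arcsin\delta .
\]
\end{prop}
\pf By proposition \ref{skel}(2), $X_t$ contains a point $p=[e_1:y]$ with $|y|>t^2$ and a point $q=[e_{d-1}:y]$ with $|y|<t^{2(d-1)}$. Take a path of length $l$ in $X_t$ from $p$ to $q$. Let $s_j$ be the first time at which $|y|=t^{2j}$. Then $s_1<\dots<s_{d-1}$.

The differential of the projection $[x:y]\mapsto[x]$ has norm $\sqrt{1+|y|^2}$. So the projected path in $\CP^n$ has length at most $\sqrt{1+4t^2}\,l$. By proposition \ref{skel}(1), at time $s_j$ it is within $\arcsin\delta$ of the hyperplane $H_j=\{x_j=0\}$. Insert detours of total length at most $2(d-1)\arcsin\delta$, so that the new path is on $H_j$ at time $s_j$.

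The part before $s_1$ joins $[e_1]$ to $H_1$, and the part after $s_{d-1}$ joins $H_{d-1}$ to $[e_{d-1}]$. Each has length at least $\pi/2$. For $0\leq i<\lfloor(d-2)/n\rfloor$, the part between $s_{1+in}$ and $s_{1+(i+1)n}$ meets all the coordinate hyperplanes. By lemma \ref{walls} it also has length at least $\pi/2$.
\epf

\section{Area and holonomy}
Let $I:\mathbb{R}\to[0,\pi]$ be the $\pi$-periodic function that equals $2\sqrt{a(\pi-a)}$ on $[0,\pi]$. It is an increasing concave function of the distance from $a$ to $\pi\mathbb{Z}$, and $I(0)=0$. Hence $I$ is even and $I(a+a')\leq I(a)+I(a')$. Also
\begin{equation}\label{int}
\int_0^\pi\frac{da}{I(a)}=\frac\pi2 .
\end{equation}

\begin{lm}\label{hol}
If the Hopf bundle has holonomy $e^{i\theta}$ along a smooth loop in $\CP^N$, then the loop has length at least $I(\theta/2)$.
\end{lm}
\pf Take $\theta\in[0,2\pi)$. Let $\psi:[0,1]\to S^{2N+1}$ be a horizontal lift of constant speed $l$, so that $\psi(1)=e^{i\theta}\psi(0)$. Expand $\psi(s)=\sum_kv_ke^{i\mu_ks}$, where $\mu_k=\theta+2\pi k$. Integrating $|\psi|^2=1$, $\langle\psi',\psi\rangle=0$ and $|\psi'|^2=l^2$ gives
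\[
\sum|v_k|^2=1,\qquad\sum\mu_k|v_k|^2=0,\qquad\sum\mu_k^2|v_k|^2=l^2 .
\]
For every integer $k$ we have $(\mu_k-\theta)(\mu_k-\theta+2\pi)\geq0$. Summing with the weights $|v_k|^2$ gives $l^2\geq\theta(2\pi-\theta)$.
\epf

\begin{prop}\label{iso}
Let $\Omega$ be a smoothly bounded domain of area $a$ in a smooth projective curve. Then $\partial\Omega$ has length at least $I(a)$.
\end{prop}
\pf Up to sign, the curvature of the Hopf bundle is twice the K\"ahler form, and on a complex curve the K\"ahler form is the area form. So the holonomy angles $\theta_i$ of the boundary circles satisfy $\sum\theta_i\equiv\pm2a$ modulo $2\pi$. By lemma \ref{hol}, the boundary has length at least $\sum I(\theta_i/2)\geq I(a)$.
\epf

\begin{prop}\label{upper}
A smooth connected curve $X\subset\CP^N$ of degree $d$ satisfies $\diam X\leq\pi d/2$. The inequality is strict if $d\geq2$.
\end{prop}
\pf Let $\kappa>0$ be the Cheeger constant of $X$, and put
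\[
I_1(a)=\max\big(I(a),\ \kappa\min(a,\pi d-a)\big),\qquad\Psi(a)=\int_0^a\frac{da'}{I_1(a')} .
\]
Proposition \ref{iso} holds with $I_1$ in place of $I$. By (\ref{int}), $\Psi(\pi d)\leq\pi d/2$. This is strict for $d\geq2$, because then $I_1>I$ near $a=\pi$.

Let $f$ be a smooth function on $X$ with $|\nabla f|\leq1$, and let $a(\tau)$ be the area of $\{f<\tau\}$. At a regular value $\tau\in(\min f,\max f)$,
\[
a'(\tau)=\int_{f=\tau}\frac1{|\nabla f|}\geq{\rm Length}\{f=\tau\}\geq I_1(a(\tau)).
\]
So the increasing function $\Psi\circ a$ has derivative at least $1$ almost everywhere on this interval. Hence $\max f-\min f\leq\Psi(\pi d)$. Every distance function $\dist_X(p,\cdot)$ is a uniform limit of such functions $f$.
\epf

\section{The two diameter theorems}
{\bf\S\ 4.1 The plane curve theorem:} For curves, the bounds of the last two sections agree.

\begin{theorem}\label{T1}
$D(1,d)=\pi d/2$ for every $d\geq1$. For $d\geq2$ the supremum is not attained.
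\end{theorem}
\pf The case $d=1$ is clear. For $d\geq2$, proposition \ref{upper} gives $\diam X<\pi d/2$. Proposition \ref{long} with $n=1$ gives $\liminf_{t\to0}\diam X_t\geq\pi d/2$.
\epf

\noindent{\bf\S\ 4.2 The hypersurface theorem:} In higher dimension we obtain the upper bound from curve sections.

\begin{theorem}\label{T2}
Every connected complex submanifold $X\subset\CP^N$ of degree $d$ has $\diam X\leq\pi d/2$. For $n\geq1$ and $d\geq2$,
\[
\frac{\pi d}{2n}\leq\frac\pi2\Big(\Big\lfloor\frac{d-2}n\Big\rfloor+2\Big)\leq D(n,d)\leq\frac{\pi d}2 .
\]
\end{theorem}
\pf The lower bound is proposition \ref{long} with $t\to0$. For the upper bound, let $\dim X=n\geq2$ and let $p\neq q$ be points of $X$. The linear forms that vanish at $p$ and $q$ induce a space of dimension at least $n-1$ of covectors on $T_pX$, and likewise on $T_qX$. So some linear space of codimension $n-1$ passes through $p$ and $q$ and is transverse to $X$ at both points. Every nearby linear space meets $X$ near $p$ and near $q$. By Bertini's theorem, a generic one cuts out a smooth connected curve of degree $d$. Apply proposition \ref{upper} to this curve, and let the perturbation tend to zero.
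\epf

\begin{co}
Let $M$ be a projective manifold with a Riemannian metric, $L$ a holomorphic line bundle, and $E$ a holomorphic vector bundle of rank $r$. Every component of the zero set of a transverse holomorphic section of $E\otimes L^k$ has diameter $O(k^r)$, uniformly in the section.
\end{co}
\pf Fix a projective embedding of $M$. The induced metric is comparable to the given one. The degree of the zero set is computed from $c_r(E\otimes L^k)$, so it is $O(k^r)$.
\epf

\noindent{\bf Remark:} The hypersurfaces $X_t$ are also asymptotically extremal when $2\leq d\leq n/2+1$, where $D(n,d)=\pi$. Indeed, for $p,q\in X$, asking that the lines $pz$ and $qz$ lie in $X$ imposes $2d-1\leq n+1$ equations on $z\in\CP^{n+1}$. So $p$ and $q$ are joined by at most two lines. We do not know whether the $X_t$ are asymptotically extremal for all $n$ and $d$.

\section{The evenly distributed case}
Let $X=\{P=0\}\subset\CP^{n+1}$ be smooth of degree $d$, and put $h=\log(|P(z)|/|z|^d)$. The norm $\|h\|_1$ in $L^1(\CP^{n+1})$ measures how far the current of $X$ is from a multiple of the K\"ahler form.

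We represent points by unit vectors. The \textsf{chart at} $x$ is the map $w\mapsto[x+w]$, $w\in x^\perp$. For $x\in X$, split $w=(w',w'')$ into its tangent and normal parts. Call $\varrho\leq1/2$ a \textsf{graph radius} of $X$ if, for every $x\in X$, the part of $X$ in $\{|w'|,|w''|<\varrho\}$ is the graph of a holomorphic function on $\{|w'|<\varrho\}$ with gradient at most $1$.

Until theorem \ref{T4} we take $n=1$. Write $dA$ for the area measure of $X$, and ${\cal E}(f)=\int_X|\nabla f|^2dA$. In the chart at $x$, let $\pi\rho^2\Theta(x,\rho)$ be the Euclidean area of $X\cap\{|w|<\rho\}$, and let $M_x(\rho)$ be the mean of $\log|P(x+w)|$ over $|w|=\rho$. By the Jensen--Lelong formula, $\Theta(x,\rho)=dM_x/d\log\rho$, and this function is nondecreasing in $\rho$ and at most $d$.

We will intersect $X$ with random translates of itself. Fix a smooth probability density on complex $3\times3$ matrices $B$ that is invariant under left and right multiplication by $U(3)$, positive for $\|B\|\leq5/2$, and zero for $\|B\|\geq3$ (operator norm). For $s\in\mathbb{C}$ put $G_s=1+sB$. For $r>0$, almost surely there are exactly $d^2$ pairs $(x,y)\in X\times X$ with $x=G_ry$ in $\CP^2$. Let $\nu_r$ be the expectation of their counting measure, and set
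\[
\Phi_r(f)=\Big(\int|f(x)-f(y)|^2d\nu_r\Big)^{1/2}.
\]

Write $B$ in blocks with respect to $\mathbb{C}x\oplus x^\perp$, with diagonal blocks $\beta,B'$ and lower left block $b\in x^\perp$. In the chart at $x$, the points $G_sx$ and $G_s^{-1}x$ have coordinates $sb/(1+s\beta)$ and $-s(1+sB')^{-1}b$. If $\gamma(s)$ is either of these, then
\begin{equation}\label{orb}
\tfrac23|s||b|\leq|\gamma(s)|\leq2|s||b|\leq6|s|\qquad\mbox{for }|s|\leq\tfrac16 .
\end{equation}

\begin{lm}\label{ker}
(1) $\nu_1\geq c\,dA\otimes dA$.

(2) For $r\leq1/12$, we have $\nu_r\leq Cr^{-4}dA\otimes dA$, and $\nu_r$ is supported on pairs at distance at most $6r$ in $\CP^2$.

(3) For $r\leq1/12$, the $y$-marginal of $\nu_r$ has density at least $d/\pi-Cr^{-8}\|h\|_1$.
\end{lm}
\pf Let $G$ be a random matrix with a smooth compactly supported density. By the coarea (Kac--Rice) formula, the expected counting measure of the pairs $x=Gy$ has density
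\[
p_y(x)\,\E\big(|\tau_x\wedge dG(\tau_y)|^2\ \big|\ Gy=x\big).
\]
Here $p_y$ is the density of the random point $Gy\in\CP^2$, and $\tau_x,\tau_y$ are unit tangent vectors of $X$. Suppose that the law of $G$ is left and right $U(3)$-invariant. Then the expression is constant, because $U(3)$ acts transitively on unit tangent vectors of $\CP^2$. The constant is $\pi^{-2}$, since the total mass is $d^2$. The law of $G_1$ dominates a multiple of such an invariant law supported in $\|G\|\leq3/2$. This proves (1).

We have $G_ry=y+r\xi$, where $\xi=By$ has a smooth, radial, compactly supported density on $\mathbb{C}^3$ that does not depend on $y$. For $r\leq1/12$ it follows that $p_y\leq Cr^{-4}$, and $dG_r$ is bounded. Together with (\ref{orb}), this proves (2).

By the Poincar\'e--Lelong formula on $X$, the counting measure of the points $y$ is $\frac d\pi dA+\frac1{2\pi}\Delta_X\log|P(G_ry)|$. The expectation of $\log|P(G_ry)|$ is $h_r(y)+d\,\E\log|y+r\xi|$, where $h_r(y)=\E\,h([y+r\xi])$. The second term is constant. The first is a convolution in $\mathbb{C}^3$ with a smooth kernel of scale $r$, so $\|h_r\|_{C^2(\CP^2)}\leq Cr^{-8}\|h\|_1$. Since $X$ is minimal, $\Delta_Xh_r$ is the trace of the ambient Hessian on $TX$. This proves (3).
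\epf

For $x\in X$, count the $s$ with $0<|s|\leq r$ for which $G_s$ is invertible and $G_sx\in X$. Add the corresponding count for $G_s^{-1}x$, and let $N_r(x)$ be the expectation of the sum.

\begin{lm}\label{count}
$N_r(x)\leq3d$ for all $r$, and $N_r(x)\leq C\,\Theta(x,12r)$ for $r\leq1/12$.
\end{lm}
\pf $P(G_sx)$ and $P({\rm adj}(G_s)x)$ are polynomials in $s$ of degree at most $d$ and $2d$, and almost surely they are nonzero. This gives the first bound.

Let $\gamma$ be as in (\ref{orb}). By Jensen's formula, $\log2$ times the number of zeros of $P(x+\gamma(s))$ in $|s|\leq r$ is at most the difference of the means of $\log|P(x+\gamma(s))|$ over $|s|=2r$ and $|s|=r$. The law of $\gamma(s)$ depends only on $|s|$ and is invariant under $U(x^\perp)$. So the expectation of this difference is
\[
\E\big(M_x(|\gamma(2r)|)-M_x(|\gamma(r)|)\big).
\]
Both terms are integrable, since $\log|b|$ is. By (\ref{orb}), $|\gamma(2r)|\leq\min(12r,\,6|\gamma(r)|)$. Hence the expectation is at most $\Theta(x,12r)\log6$.
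\epf

\begin{prop}\label{cap}
Let $f$ be a smooth real function on $X$.

(1) For $0<r'<r$,
\[
\Phi_r(f)\leq\Phi_{r'}(f)+\Big(\frac1\pi\log\frac r{r'}\cdot\sup_XN_r\cdot{\cal E}(f)\Big)^{1/2}.
\]

(2) If $\varrho$ is a graph radius and $r\leq\varrho/100$, then $\Phi_r(f)^2\leq C{\cal E}(f)$.
\end{prop}
\pf The matrices $G$ that are singular, or for which $GX$ is not transverse to $X$, lie in a proper algebraic subset. Almost surely the line $s\mapsto G_s$ meets this subset at finitely many $s$. Since $B$ and $e^{i\theta}B$ have the same law, almost surely none of these $s$ is real and positive. Away from them, the solutions $(x_k(s),y_k(s))$ of $x=G_sy$ are locally holomorphic in $s$. Put $u_k=f(x_k)-f(y_k)$ and
\[
e(s)=\sum_k\big(|\nabla f(x_k)|^2|x_k'|^2+|\nabla f(y_k)|^2|y_k'|^2\big).
\]
Follow the solutions along the real segment $[r',r]$. The Cauchy--Schwarz inequality gives
\[
\sum_k|u_k(r)-u_k(r')|^2\leq2\log\frac r{r'}\int_{r'}^re(s)\,s\,ds .
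\]
Now $\E\,e(s)$ depends only on $|s|$, and $|x_k'|^2$, $|y_k'|^2$ are the Jacobians of the holomorphic maps $x_k,y_k$. By the area formula,
\[
\E\int_{r'}^re(s)\,s\,ds=\frac1{2\pi}\E\int_{r'<|s|<r}e\ \leq\ \frac1{2\pi}\int_X|\nabla f|^2N_r\,dA .
\]
Since $\Phi_r(f)^2=\E\sum_ku_k(r)^2$, (1) follows from the triangle inequality.

For (2), choose a maximal set of points $z_i\in X$ that are $r$-separated in $\CP^2$. Let $D_i\subset X$ be the graph over $|w'|<8r$ in the chart at $z_i$. These discs have bounded overlap, and the sets $D_i\times D_i$ cover the support of $\nu_r$. The Poincar\'e inequality on a disc gives
\[
\int_{D_i\times D_i}|f(x)-f(y)|^2dA\,dA\leq Cr^4\int_{D_i}|\nabla f|^2dA .
\]
Now sum over $i$ and use lemma \ref{ker}(2).
\epf

\begin{theorem}\label{T3}
A smooth plane curve of any degree with graph radius $\varrho$ satisfies $\lambda_1\geq c/\log(1/\varrho)$.
\end{theorem}
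\pf If $f$ has mean zero, lemma \ref{ker}(1) gives
\begin{equation}\label{var}
\Phi_1(f)^2\geq c\,d\int_Xf^2dA .
\end{equation}
Apply proposition \ref{cap} with $r=1$ and $r'=\varrho/100$. As $N_1\leq3d$, we get $\Phi_1(f)^2\leq Cd\log(1/\varrho)\,{\cal E}(f)$.
\epf

When $X$ is evenly distributed, the small scales contribute little and the logarithm disappears.

\begin{prop}\label{even}
There are absolute constants $c_0,C_0>0$ with the following property. Let $K>0$, and let $d$ be large enough in terms of $K$. If a smooth plane curve of degree $d$ has graph radius $d^{-K}$ and an equation with $\|h\|_1\leq\sqrt d$, then $\lambda_1\geq c_0$ and $\diam X\leq C_0$.
\end{prop}
\pf On $\CP^2$ we have $\Delta h=2\pi\,dA-4d$ as distributions. Testing against a cutoff function of scale $\rho\leq1$ gives $\Theta(x,\rho)\leq C(d\rho^2+\rho^{-4}\|h\|_1)$. This is at most $Cd\rho^2$ for $\rho\geq d^{-1/20}$. Since $\Theta$ is monotone, lemma \ref{count} yields
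\[
N_r\leq Cd\,\max(r,d^{-1/20})^2\qquad\mbox{for }0<r\leq1 .
\]
Apply proposition \ref{cap}(1) along the radii $r,r/2,r/4,\dots$ until part (2) applies. This takes $O((K+1)\log d)$ steps, so
\[
\Phi_r(f)\leq C\big(r+(K+1)d^{-1/20}\log d\big)\sqrt{d\,{\cal E}(f)} .
\]
Put $r_0=d^{-1/30}$. For large $d$ we conclude that
\begin{equation}\label{pp}
\Phi_r(f)^2\leq Cd\,r^2\,{\cal E}(f)\qquad\mbox{for }r_0\leq r\leq1 ,
\end{equation}
with $C$ independent of $K$. By approximation this holds for Lipschitz $f$. Taking $r=1$ and using (\ref{var}), we get $\lambda_1\geq c_0$.

Now let $r_0\leq r\leq1/12$, and let $f$ vanish outside a set $S$ of area at most $c_1dr^4$. Keep only the pairs with $x\notin S$. By parts (2) and (3) of lemma \ref{ker},
\[
\Phi_r(f)^2\geq\Big(\frac d\pi-Cr^{-8}\sqrt d-Cc_1d\Big)\int_Xf^2dA\geq\frac d4\int_Xf^2dA ,
\]
provided that $c_1$ is a small absolute constant and $d$ is large. With (\ref{pp}), this gives an absolute constant $C_1$ such that
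\begin{equation}\label{fk}
\int_Xf^2dA\leq\tfrac12(C_1r)^2\,{\cal E}(f).
\end{equation}

Fix $p\in X$, and let $V(\tau)$ be the area of the intrinsic ball of radius $\tau$ about $p$. Put $l=C_1r$. If $V(\tau+l)\leq c_1dr^4$, we can apply (\ref{fk}) to $f=\min\big(l,(\tau+l-\dist_X(p,\cdot))_+\big)$, and we get $V(\tau)\leq\frac12V(\tau+l)$. So in every case
\[
V(\tau+C_1r)\geq\min\big(2V(\tau),\ c_1dr^4\big).
\]
The graph radius gives $V(1)\geq cd^{-2K}$. After $O((K+1)\log d)$ steps with $r=r_0$, we obtain $V(2)\geq c_1dr_0^4$ for large $d$. Next take four steps with each of $r=2r_0,4r_0,\dots$, as long as $r\leq1/12$. Each group of four raises the lower bound from $c_1d(r/2)^4$ to $c_1dr^4$. Together these steps add at most $C_1$ to the radius. Thus $V(2+C_1)\geq24^{-4}c_1d$ for every $p$.

Since $X$ has area $\pi d$, it contains only a bounded number of disjoint balls of radius $2+C_1$. Placing such balls along a minimizing geodesic bounds the diameter.
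\epf

A \textsf{random hypersurface} of degree $d$ is the zero set of $P=\sum_{|\alpha|=d}a_\alpha\binom d\alpha^{1/2}z^\alpha$, where the $a_\alpha$ are independent standard complex Gaussians. This is the unitarily invariant model studied in \cite{AG}.

\begin{theorem}\label{T4}
For every $n\geq1$ there are $c,C>0$ such that a random hypersurface $X\subset\CP^{n+1}$ of degree $d$ satisfies
\[
\lambda_1(X)\geq c\qquad\mbox{and}\qquad\diam X\leq C
\]
with probability tending to $1$ as $d\to\infty$.
\end{theorem}
\pf Call an event negligible if its probability is $O(d^{-m})$ for every $m$. For a unit vector $z$, $P(z)$ is a standard Gaussian. So every moment of $\|h\|_1$ is bounded independently of $d$, and the event $\|h\|_1>\sqrt d$ is negligible.

We next show that for each $m$ there is $K$ such that $d^{-K}$ is a graph radius with probability $1-O(d^{-m})$. (A bound of this kind is also proved in \cite{AG}.) Outside a negligible event, $|P|\leq(\sum|a_\alpha|^2)^{1/2}\leq d^{n+2}$ on the unit sphere. Then Cauchy's estimates give $|\nabla^2P|\leq Cd^{n+4}$ for $|z|\leq1+1/d$. If moreover $|\nabla P|\leq\eta<1$ somewhere on the sphere, then $|\nabla P|\leq2\eta$ on a subset of $\CP^{n+1}$ of volume at least $c(\eta d^{-n-4})^{2n+2}$. The vector $\nabla P(z)\in\mathbb{C}^{n+2}$ is Gaussian with covariance at least the identity. So the expected volume of $\{|\nabla P|\leq2\eta\}$ is at most $C\eta^{2n+4}$, and this case has probability at most $C\eta^2d^{(n+4)(2n+2)}$. Otherwise, $c\eta d^{-n-4}$ is a graph radius by the implicit function theorem. (The radial derivative of $P$ vanishes on $X$.) Taking for $\eta$ a suitable negative power of $d$ proves the claim.

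Call a plane curve good if it is smooth and satisfies the conclusion of proposition \ref{even}. We have shown that a random plane curve is good outside a negligible event. This proves the theorem for $n=1$.

Let $n\geq2$. The restriction of $P$ to a fixed plane defines a random plane curve. Choose $K$ as above for $m=1$, and put $m'=4nK+3$. By Fubini's theorem and Markov's inequality, with probability tending to $1$ the hypersurface $X$ has graph radius $\varrho=d^{-K}$, and the planes $\Pi$ for which $X\cap\Pi$ is not good have Haar measure at most $d^{-m'}$. Fix such an $X$.

Choose $\Pi$ at random, and then choose two independent uniform points $x,x'$ on $X\cap\Pi$. By Crofton's formula each of them is uniform on $X$. We claim that their joint law is at least $c$ times the uniform law on $X\times X$. Write $\Pi=\{\ell=0\}$, where $\ell$ consists of $n-1$ independent standard Gaussian linear forms. By the Kac--Rice formula, the joint density with respect to volume is
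\[
(\pi d)^{-2}\,p(x,x')\,\E\big(J_xJ_{x'}\ \big|\ \ell(x)=\ell(x')=0\big).
\]
Here $p(x,x')\geq\pi^{-2(n-1)}$ is the density of $(\ell(x),\ell(x'))$ at the origin, and $J_x$ is the normal Jacobian of $\ell$ on $T_xX$. Under the conditioning, $\ell$ is standard Gaussian on $\{x,x'\}^\perp$, and this space meets $T_xX$ in dimension at least $n-1$. So $J_x$ is at least the squared modulus of the determinant of a standard Gaussian matrix of size $n-1$. Hence $J_x\geq c$ with probability at least $3/4$, and the same is true of $J_{x'}$. Since $X$ has volume $\pi^nd/n!$, the claim follows.

Given two intrinsic balls of radius $\varrho$ in $X$, the probability that $x$ lies in the first and $x'$ in the second is at least $c(\varrho^{2n}/d)^2$. For large $d$ this exceeds $d^{-m'}$. So some good curve meets both balls, and $\diam X\leq C_0+1$.

Finally, suppose $\lambda_1(X)\leq1$, and let $f$ be a first eigenfunction with mean square $1$. Moser's local estimate in the graph charts gives $\|f\|_\infty^2\leq Cd\varrho^{-2n}$. Use the claim, and then the Poincar\'e inequality on the good curves:
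\[
2c\leq\E|f(x)-f(x')|^2\leq\frac2{c_0}\E|\nabla f(x)|^2+4d^{-m'}\|f\|_\infty^2=\frac{2\lambda_1(X)}{c_0}+o(1).
\]
So $\lambda_1(X)$ is bounded below.
\epf

\noindent{\bf Remark:} Both bounds in theorem \ref{T4} have the right order. Every hypersurface has diameter at least $\pi/2$, since it meets the polar hyperplane of each of its points, and $\lambda_1$ is bounded above in terms of $n$ by \cite{BLY}. We have not determined the limiting laws of these quantities, and we have not treated random submanifolds of other ambient varieties.

\end{document}
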